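# A ring in a gel relaxes more slowly than $n^{5/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an ideal ring polymer of length $n$ which moves among fixed obstacles by the diffusion of kinks. Obukhov, Rubinstein and Duke predicted in 1994 that its relaxation time is of order $n^{5/2}$ and its diffusion coefficient of order $n^{-2}$. We prove that, in the standard lattice model, both predictions are wrong by a power of $n$.

The same argument applies to the Fredkin and Motzkin spin chains. It improves the best known bound on their dynamical exponent from $z\ge 5/2$ to $z>5/2$. It also shows that the gap of the open chains is $O(n^{-3-\varepsilon})$, which rules out the order $n^{-3}$ suggested by Bravyi, Caha, Movassagh, Nagaj and Shor. The proof builds on an idea used to invert the cut-tree transform: lengths in a random tree can be read from the masses of its fragments.

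## 1. Introduction

### 1.1. Moving kinks

Take a closed nearest-neighbour walk $\omega=(\omega_x,\ x\in\mathbb Z/n\mathbb Z)$ in $\mathbb Z^\nu$, where $\nu\ge2$ and $n$ is even. It has a *kink* at $x$ if $\omega_{x-1}=\omega_{x+1}$, and it is a *ring* if it can be shrunk to a point by erasing kinks. Let the tip of each kink jump at rate one to each of the other neighbours of its base. This is the model of Evans and Edwards [8] for a polymer in a gel, applied to a ring which is not linked with the gel.

Up to translation, the ring is a finite reversible Markov chain with uniform stationary law. Write $T_n$ for its relaxation time, the inverse of its spectral gap. Its diffusion coefficient in equilibrium is
$$D_n=\limsup_{t\to\infty}\frac{\mathbf E|\omega_0(t)-\omega_0(0)|^2}{2\nu t}.$$

A ring is doubly folded along a tree, whose main branches have length of order $\sqrt n$. Rubinstein [16] likened its motion to that of an entangled linear chain. Obukhov, Rubinstein and Duke [15] later predicted, with support from simulations, that
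$$T_n\approx n^{5/2},\qquad D_n\approx n^{-2}.\tag{1}$$
This picture has since served as a basis for theories of melts of rings; see [19].

### 1.2. Spin chains

The exponent $5/2$ also arises for words of length $n$ in the letters $\mathsf u,\mathsf d$, or in the letters $\mathsf u,\mathsf d,\mathsf 0$. The *Fredkin moves* [7, 17] are
$$\mathsf{udu}\leftrightarrow\mathsf{uud},\qquad \mathsf{udd}\leftrightarrow\mathsf{dud},$$
and the *Motzkin moves* [4] are
$$\mathsf{0u}\leftrightarrow\mathsf{u0},\qquad \mathsf{0d}\leftrightarrow\mathsf{d0},\qquad \mathsf{00}\leftrightarrow\mathsf{ud}.$$
Up to constant factors, the Hamiltonian of the corresponding open spin chain has quadratic form
$$\sum_{\text{moves }w\leftrightarrow w'}(f(w)-f(w'))^2+\sum_w(\mathbf 1_{w_1=\mathsf d}+\mathbf 1_{w_n=\mathsf u})f(w)^2.\tag{2}$$
Its ground state is the indicator of the *balanced* words, those in which $\mathsf u$ and $\mathsf d$ are matched like brackets. We write $\Delta_n$ for the gap above the ground state.

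Performing each move at rate one gives a Markov chain on balanced words. In the periodic version, the states are the cyclic words with equally many $\mathsf u$'s and $\mathsf d$'s. In both cases we again write $T_n$ for the relaxation time. Its growth exponent is called the *dynamical exponent* $z$.

Bravyi et al. [4] proved that $\Delta_n$ is polynomial in $1/n$ for the Motzkin chain, and suggested from exact diagonalization that $\Delta_n\sim n^{-3}$. The bound $\Delta_n=O(n^{-2})$ is due to Movassagh and Shor [14] and Movassagh [13]. Polynomial upper bounds on $T_n$ are given in [5, 13]. The strongest lower bound known to us is that of McCarthy, Singh, Gopalakrishnan and Vasseur [12], who showed that $T_n\ge cn^{5/2}$ for the periodic chains.

Numerical work has not agreed on whether this is sharp. Koduvely and Dhar [10] found $z\approx2.5$ for an interface model with the same constraint, whereas Singh et al. [18] proposed $z=8/3$. Chen, Fradkin and Witczak-Krempa [6] found $z\approx 2.7$, and an exponent near $3.2$ for $1/\Delta_n$; see also [2].

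### 1.3. Results, and lengths from masses

We show that $5/2$ is not the exponent in any of these models. For each of them there is $\varepsilon>0$ such that the relevant bounds among
$$T_n\ge c\,n^{5/2+\varepsilon},\qquad D_n\le C\,n^{-2-\varepsilon},\qquad \Delta_n\le C\,n^{-3-\varepsilon}$$
hold. These are Theorems 9, 10 and 11. In particular, both parts of (1) are false. Our $\varepsilon$ is very small, and we do not determine the true exponents.

Here is an informal account of the proof. The distance in the tree between opposite points of the ring has variance of order $n$. A suitably averaged version of it changes only when a kink crosses one of about $\sqrt n$ steps on the main branches, and then by about $1/n$. Its Dirichlet energy is therefore $n^{-3/2}$, which gives $T_n\ge cn^{5/2}$. To do better, we must measure a branch while being almost insensitive to its own steps.

Addario-Berry, Dieuleveut and Goldschmidt [1] face a related problem when recovering a tree from its cut-tree, which records the masses of fragments but not the original lengths. In the Brownian case they obtain the length of a path as a limit of sums of square roots of fragment masses.

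We use this idea edge by edge, although we need none of their theorems. Cut the tree at the height of an edge on a long branch. At each intermediate scale, a fragment with mass of that scale occupies a prescribed neighbouring stretch of the ring with probability about $1/4$. Hence the unit length of the edge is close to four times the proportion of scales at which this happens. Subtracting the second quantity from the first moves the sensitivity of our observable from the branch to the fragments. Different scales involve essentially different fragments, so using $M$ scales divides the energy by about $M$.

We then iterate the construction to gain a power of $n$. The iteration is in the spirit of resistance estimates on fractals [3].

### 1.4. Outline

Section 2 describes all three models as walks on trees. Section 3 contains the recursive construction, and Section 4 deduces the three theorems. Section 5 lists some questions.

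## 2. Trees and walks

### 2.1. Moves

A *walk* is a sequence $X=(X_x)$ of vertices of a tree in which consecutive terms are equal or adjacent. We write $d$ for the distance in the tree.

A ring in $\mathbb Z^\nu$ lifts to a closed walk in the universal cover of the graph $\mathbb Z^\nu$, which is the $2\nu$-regular tree. We allow any degree $s+1\ge3$, call this the *kink model*, and set $p=1/2$.

A word defines its *contour walk*: $\mathsf u$ steps to a new child, $\mathsf d$ steps to the parent, and $\mathsf 0$ stays put. We set $(s,p)=(\infty,1/2)$ in the *Fredkin model* and $(s,p)=(\infty,1/3)$ in the *Motzkin model*. A Fredkin move carries a leaf across one step of the walk. A Motzkin move shifts an idle step, or exchanges a leaf for two idle steps.

In each model, moves can be assigned to sites $y$ so that the following hold.

- There are boundedly many moves at $y$, and they are determined by $X_{y-1},\dots,X_{y+2}$.
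- A move at $y$ changes only $X_y$ and $X_{y+1}$, each by distance at most $2$.
- If $s=\infty$, each new position is one of $X_{y-1},\dots,X_{y+2}$, or is a child of one of them which $X$ never visits.

For a function $f$ of the walk with values in a normed space, let $\nabla_yf$ be the largest value of $\|f(X')-f(X)\|$ over moves $X\to X'$ at $y$, or $0$ if there are none. Put $\Gamma f=\sum_y(\nabla_yf)^2$. The variational formula for the gap gives
$$T_n\ge c\,\frac{\operatorname{Var}F}{\mathbf E[\Gamma F]}\tag{3}$$
for every non-constant real function $F$ of the state. Unless otherwise stated, positive constants $c,C$ depend only on the model and on the parameter $\delta$ introduced below.

### 2.2. The free walk

Consider the tree in which every vertex has one parent and $s$ children. Give the vertices integer heights, increasing by one from parent to child. If $s=\infty$, index the children by $[0,1]$.

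The *free walk* steps to the parent with probability $p$, steps to a uniform child with probability $p$, and otherwise stays put. Under $\mathbf P_h$, let $(X_x,x\ge0)$ and $(X_{-x},x\ge0)$ be independent free walks from a vertex of height $h$. Write $S_x$ for the height of $X_x$. When $s=\infty$, $X$ is almost surely the contour walk of the increments of $S$.

Let $\mathbb P=\sum_{h\in\mathbb Z}\mathbf P_h$, and write $\mathbb E$ for integration against this $\sigma$-finite measure. We only integrate functions which are invariant under height-preserving automorphisms. On these, $\mathbb P$ is invariant under time reversal and time shifts. For the latter, note that $(S_0,S_1)$ and $(S_{-1},S_0)$ have the same distribution. In both cases the heights determine the pair of vertices up to automorphism, and the rest of $X$ consists of independent free walks from the two vertices.

We use the following standard consequences of reflection and optional stopping. For $h,t\ge1$,
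$$\frac c{\sqrt t}\le\mathbf P_h(S>0\text{ on }[0,t])\le\frac{Ch}{\sqrt t},\qquad \mathbf E_h[S_t;\,S>0\text{ on }[0,t]]=h.\tag{4}$$
Moreover, $\min_{[0,t]}S$ takes any given value with probability at most $C/\sqrt t$.

### 2.3. Rings

From now on, a *ring* is a closed walk of even length $n$ with the stationary law of one of our models. When $s=\infty$, it is the contour walk of a uniform balanced word, or of a uniform cyclic word with equally many $\mathsf u$'s and $\mathsf d$'s.

Fix $\delta\in(0,1/100)$. Whenever we discuss walks of length $n$, we take $n$ large and set
$$k=\lfloor n^{1-3\delta}\rfloor,\qquad K=k+2,\qquad L=n^{1/2-\delta}.$$
Call a ring *typical* if its diameter in the tree lies in $[100L,n^{1/2+\delta}]$, and $d(X_x,X_y)\le L$ whenever $x$ and $y$ are at most $K$ apart in $\mathbb Z/n\mathbb Z$. Call two sites *distant* if they are at least $n/5$ apart in $\mathbb Z/n\mathbb Z$.

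**Lemma 1.**

1. *A ring is typical with probability at least $1-C\exp(-cn^\delta)$.*
2. *For each fixed $\theta>0$, the events $\{\text{diameter}\le\theta\sqrt n\}$ and $\{d(X_0,X_{n/2})\ge\sqrt n\}$ have probabilities bounded away from zero.*
3. *Let $a,b$ be distant, and root the tree at $X_b$. Let $f\ge0$ be an invariant function of $(X_x,|x|\le K)$ which is unchanged by adding a constant to all heights. Then*
$$\mathbf E\big[f(X_{a+\cdot});\ X_b\text{ is not visited during }[a-K,a+K]\big]\le C\,\mathbf E_0[f].$$

*Proof.* We treat cyclic words at the end. In the other cases, the law of the ring up to isomorphism is invariant under rotation of $\mathbb Z/n\mathbb Z$. For $s=\infty$ this is because the ring is encoded by a uniform non-crossing pairing, or partial pairing, of its steps.

The *profile* $(d(X_0,X_x),0\le x\le n)$ is a non-negative path from $0$ to $0$. Its law is proportional to a *weight*: the product of the step probabilities of $S$, with an additional factor $\lambda=1+1/s\le3/2$ for each step from $0$ to $1$. Given the profile, each outward step chooses a uniform child.

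Let $Z_t(h)$ be the total weight of non-negative paths of length $t$ from $h$ to $0$. The generating function $g$ of the passage time of $S$ from $1$ to $0$ satisfies $g=pz+(1-2p)zg+pzg^2$. Hence
$$\sum_tZ_t(h)z^t=\frac{g^h}{1-(1-2p)z-\lambda pzg}=\frac{g^{h+1}}{pz(1-(\lambda-1)g^2)}.$$
By the hitting time theorem,
$$Z_t(h)=\frac1p\sum_{j\ge0}(\lambda-1)^j\,\frac{h+2j+1}{t+1}\,\mathbf P_0(S_{t+1}=h+2j+1).$$
Gaussian estimates for $S$ now give, for $t\ge1$,
$$Z_{2t}(0)\asymp t^{-3/2},\qquad Z_t(h)\le C/t,\qquad Z_t(h)\le C\exp(-ch^2/t).\tag{5}$$

We have $\mathbf P(d(X_0,X_t)=h)\le\lambda Z_t(h)Z_{n-t}(h)/Z_n(0)$. With (5) and a union bound, this proves the upper bounds on distances in part 1.

For the lower bound, put $h=\lfloor100L\rfloor$, $\beta=\pi/(h+4)$ and $u(j)=\sin((j+3)\beta)$. The transfer matrix of the weight, restricted to $\{0,\dots,h\}$, sends $u$ to at most $\mu u$, where $\mu=1-2p(1-\cos\beta)$. At $j=0$ this uses $(\lambda-1)\sin4\beta\le\sin2\beta$. The profiles confined to $[0,h]$ therefore have total weight at most $\mu^n\le\exp(-cn^{2\delta})$, and part 1 follows.

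By (5), the law of the profile is at least a constant times its law for $\lambda=1$. The latter converges after rescaling to that of a Brownian excursion [9]. This gives part 2.

For part 3, take $b=0$ and fix the increments of the profile on $[a-K,a+K]$, with sum $\sigma$. The two remaining pieces have lengths $t_1,t_2\ge n/10$. The probability of seeing these increments, with no zero in the interval, is at most their free probability times
$$\frac{\lambda\sum_hZ_{t_1}(h)Z_{t_2}(h+\sigma)}{Z_n(0)}\le\frac{\lambda\sqrt{Z_{2t_1}(0)Z_{2t_2}(0)}}{Z_n(0)}\le C.$$
Given the increments, children are chosen as for the free walk.

Finally, a contour walk with $j$ edges comes from exactly $j+1$ cyclic words, one for each choice of root. The periodic law thus has density proportional to $j+1$ with respect to the law just studied. Since $j\le n/2$, and $j\ge n/10$ outside an event of exponentially small probability, all three statements carry over. ∎

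## 3. Slow functions of the free walk

### 3.1. Detectors

In this section $k\ge1$ is arbitrary and $K=k+2$. Cut every edge between heights $0$ and $1$, and call the components above the cut *fragments*. The *label* of a vertex is the fragment containing it, or a special symbol if its height is at most $0$.

**Definition 2.** A *$k$-detector* assigns to a walk a vector $\varphi=(\varphi^e)$ indexed by fragments, with $\varphi^e\ge0$ and $\sum_e\varphi^e\le1$, subject to the following conditions.

1. $\varphi$ is a function of the labels of $(X_x,|x|\le k)$, and this function commutes with permutations of the fragments.
2. $\varphi^e=0$ if $e$ is not visited during $[-k,k]$.
3. $\varphi^e=1$ if the walk stays in $e$ during $[-k,k]$.

We use the $\ell^1$ norm on such vectors, and write $\kappa(k)$ for the infimum of $\mathbb E[\Gamma\varphi]$ over all $k$-detectors.

A move at $y$ can change a label only if $S_{y-1},\dots,S_{y+2}$ all lie in $[-3,4]$. The example $\varphi^e=\mathbf 1_{X_0\in e}$ therefore shows that $\kappa$ is finite. It is also non-increasing.

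Our first lemma says that a detector cannot concentrate its energy on walks which end unusually high or low. Let $W_\pm=1+|S_{\pm K}|/\sqrt K$.

**Lemma 3.** *Every $k$-detector satisfies $\mathbb E[W_-W_+\,\Gamma\varphi]\le C\,\mathbb E[\Gamma\varphi]$.*

*Proof.* Fix $y\in[-k-1,k]$; other sites contribute nothing. Let $\tau_+$ be the least $x\in[y+2,K]$ such that the label is constant on $[x,K]$. Let $\tau_-$ be the greatest $x\in[-K,y-1]$ such that it is constant on $[-K,x]$.

Condition on $\tau_\pm$ and on the walk between these times. This determines $\nabla_y\varphi$, and if $\nabla_y\varphi\ne0$ then $S_{\tau_\pm}\in[-3,4]$. Apply the Markov property at each fixed pair of values of $\tau_\pm$. The two remaining pieces of $S$ in $[-K,K]$ are then independent walks, each conditioned either to stay positive or to stay non-positive for at most $2K$ steps.

By (4), applied to $S$ or to $1-S$, the conditional means of $|S_{\pm K}|$ are at most $C\sqrt K$. The conditional mean of $W_-W_+$ is therefore bounded. Now sum over $y$. ∎

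### 3.2. Neighbouring fragments

Introduce *windows* $J_i=[3Ki-K,\,3Ki+K]$ for $i\in\mathbb Z$, and let $\mathcal F$ be generated by the walk during $J_0$. For $a<b$, let
$$Q(a,b)=\{S>0\text{ on }[3Ka+K,\,3Kb-K]\}$$
be the event that the walk stays above the cut between $J_a$ and $J_b$.

Let $\mathcal C$ be the set of fragments visited during $J_0$, either by $X$ or by a walk obtained from $X$ by one move at a site of $[-k-1,k]$. A fragment is *seen in $J_0$* if it belongs to $\mathcal C$. For $i\ne0$, it is *seen in $J_i$* if $X$ visits it during $J_i$.

Given $N\ge1$, let $G$ be the following event: whenever $-5N\le a<b\le5N$, with $a\ge0$ or $b\le0$, and some fragment is seen in both $J_a$ and $J_b$, the event $Q(a,b)$ occurs.

**Lemma 4.** $\mathbb P(G^c\mid\mathcal F)\le CN^2K^{-1/4}$.

*Proof.* If $s=\infty$, the walk never returns to a fragment it has left, and a fragment created by a move is never visited by $X$. So $G$ holds almost everywhere.

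Suppose $s<\infty$. By symmetry we may fix $0\le a<b$. Condition on the walk up to the end of $J_a$, and let $m$ be the minimum of $S$ between $J_a$ and $J_b$. The probability that $-K^{1/4}<m\le0$ is at most $CK^{-1/4}$.

Now condition also on all of $S$, and suppose that $m\le-K^{1/4}$. Take $x\in J_b$ with $S_x>0$. The ancestors of $X_x$ with heights in $(m,1]$ were chosen by independent uniform choices of children after $J_a$. Thus $X_x$ lies in any given fragment with probability at most $2^{-K^{1/4}}$.

At most $CK$ fragments are seen in $J_a$. A union bound over these fragments, over $x$ and over $(a,b)$ completes the proof. ∎

The next lemma recovers the length of one edge from the fragments beside it. Given integers $M\ge1$ and $\Lambda\ge4$, let $\mathcal L=\{\Lambda,\Lambda^2,\dots,\Lambda^M\}$. For $\ell\in\mathcal L$, put
$$E_\ell^+=Q(-2\ell,-\ell),\qquad E_\ell^-=Q(-2\ell-1,-\ell+1)\setminus Q(-\ell,0),$$
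and set
$$R=\max_\pm\Big|1-\frac4M\sum_{\ell\in\mathcal L}\mathbf 1_{E_\ell^\pm}\Big|.$$
Note that $R$ depends only on $(S_x,x\le-K)$.

**Lemma 5.** *For every $M$ there is $\Lambda\ge4$ such that $\mathbb E[R^2\mid\mathcal F]\le9W_-/M$ for all $k$.*

*Proof.* Since $R\le3$, we may assume that $W_-\le M$. Let $\Lambda\to\infty$, allowing $K$ and the starting height $S_{-K}$ to vary arbitrarily subject to this bound. By Donsker's theorem, the $M$ processes
$$\Big((6pK\ell)^{-1/2}S_{-K-\lfloor3K\ell t\rfloor},\ 0\le t\le3\Big),\qquad\ell\in\mathcal L,$$
converge jointly to independent standard Brownian motions started at $0$. The limits are independent because the increments used at smaller scales contribute negligibly at each larger one.

By (4), the probability of $Q(-\ell,0)$ tends to zero. Hence the indicators of $E_\ell^+$ and $E_\ell^-$ converge jointly to the indicator that the corresponding Brownian motion is positive on $[1,2]$. By the arcsine law, this event has probability
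$$\frac12\cdot\frac2\pi\arcsin\frac1{\sqrt2}=\frac14.$$
The conditional mean of $R^2$ therefore tends to $3/M$, uniformly in $K$ and in the starting height. ∎

### 3.3. The recursion

**Proposition 6.** *There is $\gamma\in(0,1/2)$ such that $\kappa(k)\le Ck^{-3/2-\gamma}$ for all $k$.*

*Proof.* Fix $M$, take $\Lambda$ from Lemma 5, and let $N=4\Lambda^M$. Until the last paragraph of the proof, constants do not depend on $M$, $\Lambda$, $N$ or $k$.

Let $\varphi$ be a $k$-detector, and let $\varphi_i$ be its translate centred at $3Ki$. Define
$$O_{a,b}^e=\sum_{e'\ne e}\varphi_a^{e'}\varphi_b^{e'}\in[0,1].$$
This quantity detects a fragment other than $e$ stretching from $J_a$ to $J_b$. Set
$$U^e=\frac1N\sum_{i=-2N}^{-N-1}\varphi_i^e\Big(1-\frac4M\sum_{\ell\in\mathcal L}O^e_{i-\ell,\,i-2\ell}\Big),$$
$$V^e=\frac1N\sum_{j=N+1}^{2N}\varphi_j^e\Big(1-\frac4M\sum_{\ell\in\mathcal L}O^e_{j+\ell,\,j+2\ell}\Big).$$
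The map $\Pi(x)=x_+/\max(1,\|x_+\|)$ is $2$-Lipschitz in $\ell^1$. Put
$$\Phi=\Pi\big((U^eV^e)_e\big).$$

For $k\ge36$, this is a $10Nk$-detector. Indeed, it uses only the $\varphi_i$ with $|i|\le3N$. If $e$ is not visited then $U^e=0$. If the walk stays in $e$, then every $O^e$ vanishes, so $U^e=V^e=1$, while all other coordinates are zero.

*The effect of a move.* A move changes at most one of the $\varphi_i$. By symmetry, consider one which appears in $U$, and shift time so that its index is $0$.

The vector $V$ is unchanged by the move. It satisfies $|V^e|\le3v^e$, where $v$ is the average of the $N$ leading factors $\varphi_j$ in its definition. After the shift, their indices lie in $[N,5N]$.

Let $\zeta$ be the change in $\varphi_0$; it is supported on $\mathcal C$. No monomial in $U$ contains $\varphi_0$ twice, and $\varphi_0$ can occur as $\varphi_i$, as $\varphi_{i-2\ell}$ or as $\varphi_{i-\ell}$. Hence $U^e$ changes by at most
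$$\frac{|\zeta^e|}N\Big|1-\frac4M\sum_\ell O^e_{-\ell,-2\ell}\Big|+\frac4{NM}\sum_\ell\sum_{e'\ne e}|\zeta^{e'}|\big(\varphi_\ell^{e'}\varphi_{2\ell}^e+\varphi_{-\ell}^{e'}\varphi_\ell^e\big).$$
It follows that $\Phi$ changes in norm by at most
$$\frac6N\,\|\zeta\|\,(Y_0+4Y_1+4Y_2),\tag{6}$$
where
$$Y_0=\max_{e\in\mathcal C}\,v^e\Big|1-\frac4M\sum_\ell O^e_{-\ell,-2\ell}\Big|,$$
$$Y_1=\frac1M\sum_\ell\max_{e'\in\mathcal C}\,\varphi_\ell^{e'}\sum_{e\ne e'}\varphi_{2\ell}^ev^e,\qquad Y_2=\frac1M\sum_\ell\max_{e'\in\mathcal C}\,\varphi_{-\ell}^{e'}\sum_{e\ne e'}\varphi_\ell^ev^e.$$
These variables are at most $3$ and do not depend on the move. We claim that
$$\mathbb E[Y_r^2\mathbf 1_G\mid\mathcal F]\le\frac{C\,W_-W_+}{M\sqrt N},\qquad r=0,1,2.\tag{7}$$
In proving this, we use that the walks on the two sides of $J_0$ are independent given $\mathcal F$.

*The term $Y_0$.* Work on $G$. If $e\in\mathcal C$ and $v^e>0$, then $Q(0,N)$ occurs. If $O^e_{-\ell,-2\ell}>0$, then $E_\ell^+$ occurs.

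On $E_\ell^-$, the walk lies in one fragment $e'$ throughout $J_{-2\ell}$ and $J_{-\ell}$. Since $Q(-\ell,0)$ fails, $e'\notin\mathcal C$. Thus, for every $e\in\mathcal C$,
$$\mathbf 1_{E_\ell^-}\le O^e_{-\ell,-2\ell}\le\mathbf 1_{E_\ell^+}.$$
We conclude that $Y_0\le R\,\mathbf 1_{Q(0,N)}$. By (4), $Q(0,N)$ has conditional probability at most $CW_+/\sqrt N$. Lemma 5 now gives (7).

*The term $Y_1$.* Each summand is at most $1$. Suppose that $G$ holds and the summand indexed by $\ell$ is non-zero. Then $Q(0,\ell)$ and $Q(2\ell,N)$ occur. Moreover, different fragments are visited in $J_\ell$ and $J_{2\ell}$, so $Q(0,4\ell)$ fails. Hence $Y_1\le M^{-1}\sum_\ell\mathbf 1_{A_\ell}$ on $G$, where
$$A_\ell=Q(0,\ell)\cap Q(0,4\ell)^c\cap Q(2\ell,N).$$
These events are disjoint, since $\Lambda\ge4$.

The interval defining $Q(2\ell,N)$ has length at least $NK$. It starts at most $5K\ell$ steps after time $3K\ell-K$. Therefore (4) gives
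$$\mathbb P(A_\ell\mid\mathcal F)\le\frac C{\sqrt{NK}}\,\mathbb E\Big[\mathbf 1_{Q(0,\ell)}\big(S_{3K\ell-K}+\sqrt{5K\ell}\big)\,\Big|\,\mathcal F\Big]\le\frac{CW_+}{\sqrt N}.$$
Summing over the $M$ disjoint events proves (7).

*The term $Y_2$.* On $G$ we have $Y_2\le M^{-1}\sum_\ell\mathbf 1_{B_\ell}$, where $B_\ell=Q(-\ell,0)\cap Q(\ell,N)$. If $\ell\le\ell'$, then $B_\ell\cap B_{\ell'}\subset Q(-\ell',0)\cap Q(\ell,N)$. By (4),
$$\mathbb P(B_\ell\cap B_{\ell'}\mid\mathcal F)\le\frac{CW_-}{\sqrt{\ell'}}\cdot\frac{|S_K|+\sqrt{3K\ell}}{\sqrt{NK}}\le\frac{CW_-W_+}{\sqrt N}\sqrt{\frac\ell{\ell'}}.$$
The sum of $\sqrt{\ell/\ell'}$ over such pairs is at most $2M$. This completes the proof of (7).

*Conclusion.* The variable $\Gamma\varphi_0$ is $\mathcal F$-measurable. Square (6), sum over sites, and apply (7) and Lemmas 3 and 4. Since at most $6N$ translates $\varphi_i$ are involved,
$$\mathbb E[\Gamma\Phi]\le\frac CN\Big(\frac1{M\sqrt N}+N^2K^{-1/4}\Big)\mathbb E[\Gamma\varphi].$$

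Choose $M$ so that $C/M\le10^{-3/2}/4$. This fixes $N$. Then choose $k_0\ge36$ so that the second term in the bracket is at most the first for $k\ge k_0$. For such $k$,
$$\kappa(10Nk)\le\tfrac12(10N)^{-3/2}\kappa(k).$$
Iterating, and using that $\kappa$ is finite and non-increasing, gives the result with $\gamma=\log2/\log(10N)$. ∎

### 3.4. A slow height

For each $k$, fix a $k$-detector $\varphi$ with $\mathbb E[\Gamma\varphi]\le Ck^{-3/2-\gamma}$. Write $\varphi_{(h)}$ for the same rule applied to the cut between heights $h-1$ and $h$.

We have $\|\varphi_{(h)}\|=1$ for $h\le\min_{[-k,k]}S$, and $\varphi_{(h)}=0$ for $h>\max_{[-k,k]}S$. So
$$\widetilde S=h_0+\sum_{h>h_0}\|\varphi_{(h)}\|$$
takes the same value for all integers $h_0\le\min_{[-k,k]}S$. Put
$$\eta=\widetilde S-S_0,\qquad \Theta=\sum_y\Big(\sum_h\nabla_y\varphi_{(h)}\Big)^2.$$
These are functions of the walk during $[-k,k]$ and $[-K,K]$ respectively. Neither changes when a constant is added to all heights.

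**Corollary 7.** *We have $|\eta|\le\max_{|x|\le k}d(X_0,X_x)$ and $\Gamma\widetilde S\le\Theta$. Moreover, $\mathbf E_0[\Theta]\le Ck^{-3/2-\gamma}$.*

*Proof.* The first bound holds because $\widetilde S$ lies between the minimum and the maximum of $S$ on $[-k,k]$. The second is the triangle inequality. For each $y$, only boundedly many $h$ have $\nabla_y\varphi_{(h)}\ne0$. Hence
$$\mathbf E_0[\Theta]\le C\sum_h\mathbf E_0[\Gamma\varphi_{(h)}]=C\,\mathbb E[\Gamma\varphi].\qquad∎$$

## 4. The case of rings and spin chains

Throughout this section, $\delta=\gamma/100$ and $\varepsilon=\gamma/2$. The integer $n$ is large and even, and $k,K,L$ are as in Section 2.3. Note that
$$k^{-3/2-\gamma}\le Cn^{-3/2-\gamma+6\delta}.$$

### 4.1. The relaxation time

Let $a,b$ be distant sites of a ring. Root the tree at $X_b$, and let $\eta_{ab}$ be the value of $\eta$ for the walk during $[a-k,a+k]$. If this part of the walk visits $X_b$, set $\eta_{ab}=0$ instead. Define
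$$\tilde d_{ab}=d(X_a,X_b)+\eta_{ab}+\eta_{ba}.$$
For a typical ring, $|\eta_{ab}|\le L$, and $|\eta_{ab}|\le L+4$ after any move. Let $\mathcal A_{ab}$ be the event that the ring is typical and $d(X_a,X_b)\ge3L$.

**Lemma 8.**

1. *If the ring is typical and $\mathcal A_{ab}$ fails, then $\tilde d_{ab}\le6L$ both before and after any move.*
2. *On $\mathcal A_{ab}$, a move which changes the walk during $[a-k,a+k]$ changes neither $X_b$ nor $\eta_{ba}$.*
3. $\mathbf E[\Gamma\tilde d_{ab};\mathcal A_{ab}]\le Cn^{-3/2-\gamma+6\delta}$.

*Proof.* Part 1 follows from the bounds on $\eta_{ab}$ and $\eta_{ba}$.

In part 2, the walk during $[b-k,b+k]$ is unchanged. It visits a subtree at distance at least $2L$ from $X_a$, and $X_a$ moves by at most $2$. The distances from $X_a$ to the vertices of that subtree therefore all change by the same amount, and this does not affect $\eta_{ba}$.

For such a move, the change in $\tilde d_{ab}$ is thus the change in $d(X_a,X_b)+\eta_{ab}$. This quantity is $\widetilde S$, computed around $a$ with root $X_b$. The move is still one of our moves for this choice of root, since it takes place far from $X_b$.

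The same applies with $a$ and $b$ exchanged, and all other moves leave $\tilde d_{ab}$ fixed. Part 3 now follows from part 3 of Lemma 1 and Corollary 7. ∎

**Theorem 9.** *In the kink model, and in the Fredkin and Motzkin models on either balanced or cyclic words,*
$$T_n\ge c\,n^{5/2+\varepsilon}.$$

*Proof.* Let
$$F=\frac1n\sum_a\big(\tilde d_{a,a+n/2}-6L\big)_+.$$
We always have $\Gamma F\le Cn^3$, so atypical rings contribute negligibly to its mean. By Lemma 8 and convexity,
$$\mathbf E[\Gamma F]\le Cn^{-3/2-\gamma+6\delta}.$$

For a typical ring, the summand indexed by $a$ lies between $d(X_a,X_{a+n/2})-8L$ and $d(X_a,X_{a+n/2})$. Since $L=o(\sqrt n)$, Lemma 1 and rotation invariance give $\mathbf E F\ge c_0\sqrt n$ for some $c_0>0$.

On the other hand, with probability bounded away from zero the ring is typical and has diameter at most $c_0\sqrt n/2$. On that event, $F\le c_0\sqrt n/2$. Hence $\operatorname{Var}F\ge cn$, and (3) completes the proof. ∎

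The function $F$ is invariant under rotation of the indices. The slow relaxation is therefore a property of the shape of the ring, and is not caused by the ring sliding along its own contour.

### 4.2. The diffusion coefficient

**Theorem 10.** *For rings in $\mathbb Z^\nu$ with $\nu\ge2$, we have $D_n\le C\,n^{-2-\varepsilon}$.*

*Proof.* Let $Y(\omega)\in\mathbb R^\nu$ satisfy $Y(\omega+z)=Y(\omega)+z$ for $z\in\mathbb Z^\nu$. We first recall why
$$D_n\le C\,\mathbf E[\Gamma Y].\tag{8}$$
Following Lyons and Zheng [11], let $\mathcal M_t$ be the martingale obtained by subtracting the integrated drift from $Y(\omega(t))-Y(\omega(0))$. Let $\widehat{\mathcal M}_t$ be the same quantity for the trajectory reversed on $[0,t]$. These have the same law, and the drift terms cancel in their difference. Thus
$$\mathbf E|Y(\omega(t))-Y(\omega(0))|^2=\tfrac14\mathbf E|\mathcal M_t-\widehat{\mathcal M}_t|^2\le\mathbf E|\mathcal M_t|^2\le Ct\,\mathbf E[\Gamma Y].$$
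Since $Y-\omega_0$ is bounded for fixed $n$, (8) follows.

Let $\psi$ be the covering map from the tree to $\mathbb Z^\nu$. Given $d(X_x,X_y)$, the geodesic from $X_x$ to $X_y$ projects to a uniform non-backtracking walk. Its steps $\sigma_j$ are such that the variables $\sigma_{j+1}+\sigma_j/(2\nu-1)$ are bounded martingale differences. By Azuma's inequality and Lemma 1, outside an event of probability $C\exp(-cn^\delta)$ the ring is typical and has Euclidean diameter at most $n^{1/4+\delta}$. Call such a ring *good*.

For distant $a,b$ and a vertex $v$ on the geodesic from $X_a$ to $X_b$, put
$$w_{ab}(v)=\Big(\min\{d(v,X_a)+\eta_{ab},\ d(v,X_b)+\eta_{ba}\}-3L\Big)_+.$$
Put $w_{ab}(v)=0$ off the geodesic, and let $w$ be the average of $w_{ab}$ over all distant pairs. We take
$$Y=\frac{\sum_vw(v)\psi(v)}{\sum_vw(v)},$$
with $Y=\omega_0$ if $w$ vanishes. This does not depend on the lift, and it commutes with translations. We always have $\Gamma Y\le Cn^3$, so it suffices to consider good rings.

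Choose two sites at tree distance at least $100L$, and a third site at least $n/4-1$ from both in $\mathbb Z/n\mathbb Z$. The third is at tree distance at least $50L$ from one of the first two. Shifting the two sites of this pair by at most $k$ each gives at least $k^2$ distant pairs at tree distance at least $48L$. Each has $\sum_vw_{ab}(v)\ge L^2$. Hence
$$\sum_vw(v)\ge c\,n^{1-8\delta},$$
and $w$ is still non-zero after any move.

Consider a move, and denote values after it by primes. If $\mathcal A_{ab}$ fails, then $w_{ab}=w'_{ab}=0$. This follows from Lemma 8, because the minimum defining $w_{ab}$ is at most $\tilde d_{ab}/2$.

Suppose instead that $\mathcal A_{ab}$ holds and the move affects $[a-k,a+k]$. The geodesic changes only within distance $2$ of $X_a$, where both weights vanish. At its other vertices,
$$d(v,X_a)+\eta_{ab}=\tilde d_{ab}-\big(d(v,X_b)+\eta_{ba}\big),$$
and the bracket is unchanged by Lemma 8. The case of $[b-k,b+k]$ is symmetric, and other moves do not change $w_{ab}$. So in all cases
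$$\sum_v|w'_{ab}(v)-w_{ab}(v)|\le Cn^{1/2+\delta}\,|\tilde d'_{ab}-\tilde d_{ab}|\,\mathbf 1_{\mathcal A_{ab}}.$$

Finally,
$$Y'-Y=\frac{\sum_v(w'(v)-w(v))(\psi(v)-Y')}{\sum_vw(v)}.$$
Every vertex which contributes is visited by $X$ or $X'$, so $|\psi(v)-Y'|\le Cn^{1/4+\delta}$. Thus $|Y'-Y|$ is at most $Cn^{-1/4+10\delta}$ times the average of $|\tilde d'_{ab}-\tilde d_{ab}|\mathbf 1_{\mathcal A_{ab}}$ over distant pairs. By convexity and Lemma 8,
$$\mathbf E[\Gamma Y]\le Cn^{-2-\gamma+26\delta}.$$
The theorem follows from (8). ∎

### 4.3. The gap of the open chains

The numerical results of [4] place the first excited state of (2) among words with an unmatched letter. We use words with two unmatched letters, so that the argument also covers the Fredkin chain of even length. An additional factor $n^{-1/2}$ appears because an unmatched letter is unlikely to lie in the middle of the word.

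**Theorem 11.** *For the open Fredkin and Motzkin chains, $\Delta_n\le C\,n^{-3-\varepsilon}$.*

*Proof.* Let $\mathcal W$ be the set of words whose height process, started at $2$, stays non-negative and ends at $0$. This set is preserved by moves. It contains no balanced word and no word ending in $\mathsf u$. So if $F$ is a function on $\mathcal W$ which vanishes on words starting with $\mathsf d$, then (2) gives
$$\Delta_n\le C\,\frac{\mathbf E[\Gamma F]}{\mathbf E[F^2]}.\tag{9}$$
Here the word is uniform on $\mathcal W$. Its law is that of the free walk under $\mathbf P_2$, conditioned on an event of probability $Z_n(2)\asymp n^{-3/2}$.

Let $m=\lceil n^\delta\rceil$ and $r=\lceil\sqrt k\rceil$. Consider the $m$ windows of radius $K$ centred at $n/2+3Ki$, for $1\le i\le m$. They lie in
$$I=[n/2,\ n/2+3K(m+1)]\subset[n/2,\,3n/4].$$
Write $\varphi_{(h),i}$ and $\Theta_i$ for the translates of $\varphi_{(h)}$ and $\Theta$ to the $i$th window. Define
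$$F=\frac1r\sum_{h=3}^{r+2}\ \max_{1\le i\le m}\ \sum_{e\text{ above }X_0}\varphi^e_{(h),i}\ \in[0,1],$$
where the inner sum is over fragments consisting of descendants of $X_0$. A move affects at most one window, so $\Gamma F\le r^{-2}\sum_i\Theta_i$.

Let $\xi$ be the first time at which $S=1$. The walk stays in the subtree above $X_0$ before time $\xi$ and never returns to it afterwards. If $\xi<n/2$, then $F=0$ and $\Gamma F=0$. In particular, $F$ vanishes on words starting with $\mathsf d$.

Let $\mathcal O$ be the event that $S\ge r+2$ throughout each of at least two windows. A free walk which is non-negative $K$ steps before a window has probability at least $c$ of being at least $r+2$ throughout that window. By the Markov property,
$$\mathbf P(\mathcal O^c)\le Cn^{3/2}\exp(-cm).$$
If $\mathcal O$ holds and $\xi$ lies to the right of $I$, then $F=1$ and $\Gamma F=0$.

The balanced words of length $n-2$ followed by $\mathsf{dd}$ form a proportion of $\mathcal W$ which is bounded away from zero, and they have $\xi=n-1$. Hence $\mathbf E[F^2]\ge c$.

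It remains to treat the event $\xi\in I$, on which $\min_IS\in\{0,1\}$. Given the increments on $I$, there are then at most two possible values of $S_{n/2}$. For each, the admissible paths before $I$ and after $I$ have weight at most $C/n$ apiece, by (5). (For the paths before $I$, prepend two up-steps and reverse time.) So, restricted to $\{\xi\in I\}$, the law of the increments on $I$ is at most
$$Cn^{-2}/Z_n(2)\le Cn^{-1/2}$$
times their free law. By Corollary 7,
$$\mathbf E[\Gamma F]\le Cn^{-1/2}\,m\,r^{-2}\,\mathbf E_0[\Theta]+Cn\,\mathbf P(\mathcal O^c)\le Cn^{-3-\gamma+10\delta}.$$
Substituting in (9) proves the theorem. ∎

## 5. Questions and perspectives

Our results exclude the exponents in (1) without identifying their replacements. The following problems remain open.

1. Does $\log T_n/\log n$ converge, and is the limit the same in all three models? Is it $8/3$, as proposed in [18]?
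2. What is the true decay exponent of $\kappa(k)$? This concerns a single level of a random walk, so it may be more tractable than the first question.
3. Are $1/\Delta_n$ and $n/D_n$ both of order $\sqrt n\,T_n$ in the respective models? The three bounds proved here are related in this way.
4. Obukhov, Rubinstein and Duke state (1) for rings without excluded volume, and we have treated only that case. Is there a similar correction for self-avoiding rings?
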